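# The fluctuation exponent of isotropic first passage percolation tends to zero with the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider first passage percolation on $\mathbf R^d$ in which the passage time of a curve is the integral of a random density. The density is bounded between two positive constants, has finite range, and has a law invariant under rigid motions. Let $T(0,x)$ be the passage time, $\mu$ the time constant, and $B(t)=\{x:T(0,x)\le t\}$. Physicists have long debated how the fluctuation exponent depends on $d$. The best known upper bound is $1/2-\epsilon$ for a small unspecified $\epsilon$. We show that the exponent tends to zero as $d\to\infty$. For every fixed $d$ above an absolute constant and every such density,
$$|T(0,x)-\mu|x||\le |x|^{\epsilon_d},\qquad \epsilon_d=4\sqrt{\frac{\log\log d}{\log d}},$$
outside an event of stretched exponentially small probability. It follows that $B(t)$ fluctuates from its limit shape by at most $t^{\epsilon_d}$, and that the wandering exponent is at most $(1+\epsilon_d)/2$.

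The proof passes through a bound of the same kind for ground states of directed polymers.

## 1. Introduction of the model and results.

Let $d\ge2$, and let $\omega=(\omega_z)_{z\in\mathbf Z^d}$ be independent and uniform on $[0,1]$. A *density* is a continuous random function $\rho$ on $\mathbf R^d$, Borel in $\omega$, with the following properties for some positive constants $\rho_-,\rho_+,R$.

- **(A1)** $\rho_-\le\rho\le\rho_+$.
- **(A2)** $\rho(p)$ depends only on the $\omega_z$ with $|z-p|\le R$.
- **(A3)** For every rigid motion $g$, the function $\rho\circ g$ has the same law as $\rho$.

The standard example is $\rho=\Psi(K*\xi)$. Here $\xi$ is white noise or a Poisson process, $K$ is smooth, radial and compactly supported, and $\Psi$ is continuous with values in $[\rho_-,\rho_+]$. The variable $\omega_z$ encodes the noise in the unit cube at $z$.

The *passage time* from $p$ to $q$ is
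$$T(p,q)=\inf_\pi\int_\pi\rho(x)\,|dx|,$$
where $\pi$ ranges over rectifiable curves from $p$ to $q$. The infimum is attained, and a minimizing curve is called a *route*. This is Riemannian first passage percolation, introduced by LaGatta and Wehr (2010).

By subadditivity the *time constant* $\mu=\lim_r ET(0,re_1)/r$ exists. By (A3) the asymptotic shape is the ball $B_d=\{x:\mu|x|\le1\}$. Put
$$B(t)=\{x:T(0,x)\le t\},\qquad G(t)=\{x:ET(0,x)\le t\}.$$
Following Zhang (2006), we measure the fluctuation of $B(t)$ from a set $\Gamma$ by
$$F(B(t),\Gamma)=\inf\{l\ge 0:(1-l/t)\Gamma\subset B(t)\subset(1+l/t)\Gamma\}.$$

One expects $F(B(t),tB_d)$ to be of order $t^{\chi(d)}$, with an exponent shared by lattice models, continuum models and directed polymers, and with $\chi(2)=1/3$. Zhang (2006) lists three pictures that physicists proposed for large $d$:

- $\chi(d)$ does not depend on $d$ (Kardar and Zhang (1987));
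- $\chi(d)$ decreases but stays positive (Wolf and Kertész (1987), Kim and Kosterlitz (1989));
- $\chi(d)$ vanishes above a critical dimension (Halpin-Healy (1989)).

Simulations speak against the first picture; see Oliveira (2022).

On the rigorous side, Zhang (2006) showed that the shape fluctuations for Bernoulli weights on $\mathbf Z^d$ are at least of order $\log t$ in every dimension. Nakajima (2017) extended this to general weights. Kesten (1993) and Alexander (1997) proved upper bounds with exponent $1/2$, and Benjamini, Kalai and Schramm (2003) gained a logarithm in the variance.

For the Riemannian model, Basu, Sidoravicius and Sly (2026) obtained an exponent below $1/2$ in the plane. Armstrong and Bou-Rabee (2026) then proved, for all $d\ge2$, that $T(0,x)-\mu|x|$ has exponential tails on the scale $|x|^{1/2-\epsilon}$, for some $\epsilon>0$ depending on $d$ and $\rho$. To our knowledge, no upper bound on the exponent that improves with the dimension has been proved for any of these models. We prove one that tends to zero.

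**Theorem 1.** There is an absolute constant $d_0$ with the following property. Let $d\ge d_0$, let $\rho$ be any density, and let $\epsilon_d=4\sqrt{\log\log d/\log d}$. Then there are $c,C>0$ such that for all $|x|\ge1$,
$$P\big(|T(0,x)-\mu|x||>|x|^{\epsilon_d}\big)\le C\exp(-|x|^c).\tag{1.1}$$
In particular, $\operatorname{Var}T(0,x)\le C|x|^{2\epsilon_d}$ and $0\le ET(0,x)-\mu|x|\le C|x|^{\epsilon_d}$. Moreover,
$$F(B(t),tB_d)\le t^{\epsilon_d}\ \text{ and }\ F(B(t),G(t))\le t^{\epsilon_d}\quad\text{eventually w.p.1.}\tag{1.2}$$
With probability at least $1-C\exp(-|x|^c)$, every route from $0$ to $x$ stays within distance $|x|^{(1+\epsilon_d)/2}$ of the segment $[0,x]$.

**Remark 1.** The dimension is fixed while $|x|\to\infty$. Neither $d_0$ nor $\epsilon_d$ depends on $\rho$, so the disorder may be arbitrarily strong. The theorem rules out a dimension-independent exponent $1/3$ in this model.

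**Remark 2.** The proof uses (A3) and does not cover the lattice $\mathbf Z^d$. It does not decide between the second and third pictures. The rate $\epsilon_d$ is presumably not sharp, since the second picture predicts order $1/d$.

We derive Theorem 1 from a result on a directed model with $D=d-1$ transverse dimensions. Let $m\ge1$ be an integer, let $\Lambda\subset\mathbf R\times\mathbf R^D$ be locally finite, and let $(\omega_{(t,z)})_{(t,z)\in\Lambda}$ be independent and uniform on $[0,1]$. Let $V_1,\dots,V_m:\mathbf R^D\times\mathbf R^D\to[-1,1]$ be continuous random functions, Borel in $\omega$. We write $\|\cdot\|_p$ for the $L^p$ norm and assume the following.

- **(V1)** $V_k(x,y)$ depends only on the $\omega_{(t,z)}$ with $k-1<t\le k$ and $|z-x-(t-k+1)(y-x)|\le1$.
- **(V2)** For each $k$ and all $a,b\in\mathbf R^D$ with $|a|,|b|\le m$, the function $V_k$ can be coupled with a copy $V_k'$ of itself so that
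$$\Big\|\sup_{|x|,|y|\le4m}|V_k(x+a,y+b)-V_k'(x,y)|\Big\|_D\le\frac1m .$$

By (V1), the $V_k$ are independent. Define
$$Z_m=\min\Big\{\sum_{k=1}^m\Big(\tfrac12|\gamma_k-\gamma_{k-1}|^2+V_k(\gamma_{k-1},\gamma_k)\Big):\ \gamma_k\in\mathbf R^D,\ \gamma_0=\gamma_m=0\Big\}.$$

**Theorem 2.** There is an absolute constant $D_0$ with the following property. For $D\ge D_0$ and $\epsilon=3\sqrt{\log\log D/\log D}$, there is $A=A(D)$ such that, whenever (V1) and (V2) hold,
$$E\exp\big(|Z_m-EZ_m|/(Am^{\epsilon})\big)\le4 .$$

**Remark 3.** After rescaling, Theorem 2 applies to $V_k(x,y)=U_k(y)$, where the $U_k$ are independent copies of a bounded, continuous, stationary field satisfying (A2). Then $Z_m$ is the ground state energy of a directed polymer in continuous space. Directed polymers are the setting in which the first picture was proposed.

Here is the idea. Let $\sigma(n)$ be the largest fluctuation at length $n$ over all boundary conditions. Cutting a path into $D$ pieces shows that deviations much larger than $D\sigma(n/D)$ have probability exponentially small in $D$. We can therefore take a union bound over shears in exponentially many directions. This bounds the squared transverse displacement of the route by about $nD\sigma(n/D)$, and a typical direction receives only the fraction $1/D$ of it.

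A cheap shear in that one direction then moves the route off itself, except in a bounded number of $L$ time blocks. The sheared and unsheared minima are nearly equal and also nearly independent, so both are nearly deterministic. Informally,
$$\sigma(n)\le CL^5\sigma(n/D)+C(\log L)^{3/2}\sigma(n/L),$$
with $C$ independent of $D$. We take $L$ to be a small power of $D$.

Several tools come from earlier work. Induction on scales across slabs is used by Basu, Sidoravicius and Sly (2026), and with exponential moments by Armstrong and Bou-Rabee (2026). Comparing displaced routes underlies the scaling relation of Chatterjee (2013). The interpolation by partial resampling follows the link between overlap and variance in Chatterjee (2014). Shear invariance is standard for directed models; see Bakhtin (2016). The gain from the dimension comes from Lemma 3 below, and the supremum over boundary conditions is what lets us iterate it.

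In Sections 2 and 5, constants may depend on $d$, on $\rho$ and on the fixed exponents. **In Sections 3 and 4, the constants $C,C_1,C_2$ are absolute.**

## 2. Geometric properties of the passage time

Multiplying $\rho$ by a constant, we assume $\mu=1$. Put
$$X(p,q)=T(p,q)-|p-q|.$$
This function is Lipschitz by (A1). We say that events indexed by $r$ hold *with overwhelming probability* (w.o.p.) if they fail with probability at most $C\exp(-r^c)$ for some $c,C>0$. Define
$$\chi=\inf\{\alpha>0:\ |X(0,re_1)|\le r^\alpha\text{ w.o.p.}\}.$$
The first proposition is classical. Part (b) is the argument of Howard and Newman (2001).

**Proposition 1.** (a) Let $\alpha>\chi$ and $\eta>0$. Then w.o.p. in $N$,
$$|X(p,q)|\le\max(|p-q|,N^\eta)^\alpha\quad\text{for all }|p|,|q|\le N^2 .$$

(b) If $0<\alpha<1$ and $|T(0,re_1)-ET(0,re_1)|\le r^\alpha$ w.o.p., then $\chi\le\alpha$.

(c) $\chi\le1/2$.

**Proof.** (a) Fix $\alpha'\in(\chi,\alpha)$. By (A3) and a union bound, w.o.p. $|X(p,q)|\le|p-q|^{\alpha'}$ for all lattice points of norm at most $2N^2$ with $|p-q|\ge N^{\eta\alpha'}$. Closer pairs satisfy $|X|\le CN^{\eta\alpha'}$. The Lipschitz property gives the claim.

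(b) Let $t(r)=ET(0,re_1)$. A route from $0$ to $2re_1$ crosses the sphere of radius $r$ about each endpoint. Take a union bound over $1$-nets of these two spheres and use (A3). This gives $t(2r)\ge2t(r)-Cr^\alpha$. Divide by $2r$ and iterate along $r,2r,4r,\dots$ to get $t(r)\le r+Cr^\alpha$. Subadditivity gives $t(r)\ge r$.

(c) We use a standard consequence of the convex distance inequality of Talagrand (1995). Suppose that a function $H$ of independent variables satisfies
$$H(\omega')\le H(\omega)+\sum_zc_z(\omega)1\{\omega_z\ne\omega'_z\},\qquad c_z\ge0,\qquad\sum_zc_z(\omega)^2\le v .$$
Then $H$ deviates from its median by at least $y$ with probability at most $4e^{-y^2/(4v)}$.

For $H=T(0,re_1)$, let $c_z$ be $\rho_+$ times the length of a route inside the ball of radius $R$ about $z$. By (A1), $c_z\le C$ and $\sum c_z\le Cr$. So $v\le Cr$, and (b) applies for every $\alpha\in(1/2,1)$. $\Box$

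For the rest of this section suppose $\chi>0$. Fix $\chi<\alpha'<\alpha<2/3$, and for large $N$ set
$$\delta=\chi/40,\qquad m=\lfloor N^\delta\rfloor,\qquad h=N/m,\qquad s=h^\alpha,\qquad w=\sqrt{hs}.\tag{2.1}$$
We shall cut space into $m$ slabs of width $h$. Passage times will be measured in units of $s$, and transverse distances in units of $w$. Since $\delta\le1/80$ and $\alpha<2/3$,
$$s\ge m^{39},\qquad h/s\ge s^{1/2}\ge m^{19},\qquad w/h\le m^{-9}.\tag{2.2}$$

By Proposition 1(a), the event
$$\mathcal G=\big\{|X(p,q)|\le\max(|p-q|,s)^{\alpha'}\text{ for all }|p|,|q|\le N^2\big\}$$
holds w.o.p. A route from $p$ to $q$ has length at most $C|p-q|$. So on $\mathcal G$, if $|p|,|q|\le3N$ and $|p-q|\le3h$, every point $z$ of such a route satisfies
$$|z-p|+|q-z|\le|q-p|+Ch^{\alpha'}=|q-p|+o(s).\tag{2.3}$$

We first show that $X$ hardly changes when the endpoints move a little.

**Proposition 2.** Let $N$ be large. On $\mathcal G$, if $|p|,|q|\le2N$, $h/2\le|p-q|\le2h$ and $|p-p'|,|q-q'|\le m^3s$, then
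$$|X(p,q)-X(p',q')|\le Cs/m^3 .$$

**Proof.** We move one endpoint at a time. By symmetry it suffices to bound $X(p',q)-X(p,q)$ from above, allowing $|p|,|q|\le 3N$ and $h/3\le|p-q|\le3h$.

Let $l=m^{12}s$, which is $o(h)$. Choose $z$ on a route from $p$ to $q$ with $|z-p|=l$. Put $e=(q-p)/|q-p|$, $e'=(z-p)/l$ and $y=p'-p$. Since $|q-z|\ge(q-z)\cdot e$, (2.3) gives $l(1-e\cdot e')\le s$. Hence $|e-e'|\le\sqrt2\,m^{-6}$.

On $\mathcal G$,
$$T(p',q)-T(p,q)\le T(p',z)-T(p,z)\le|le'-y|-l+4l^{2/3}\le-y\cdot e'+\frac{|y|^2}{2l}+4l^{2/3}.$$
Also $|q-p'|-|q-p|\ge-y\cdot e$. Therefore
$$X(p',q)-X(p,q)\le|y||e-e'|+\frac{|y|^2}{2l}+4m^8s^{2/3},$$
and each term is at most $Cs/m^3$ by (2.2). $\Box$

For $x\in\mathbf R^D$ write $p_k(x)=(kh,wx)\in\mathbf R^d$. The next proposition turns rotation invariance into (V2).

**Proposition 3.** For large $N$ there are $V_1,\dots,V_m$ satisfying (V1) and (V2) such that, on $\mathcal G$,
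$$\big|X(p_{k-1}(x),p_k(y))-sV_k(x,y)\big|\le Cs/m^3\quad\text{for all }k\text{ and }|x|,|y|\le5m.\tag{2.4}$$

**Proof.** *Construction.* Let $|x|,|y|\le6m$, and write $p=p_{k-1}(x)$ and $q=p_k(y)$. Parametrize the line through $p$ and $q$ as $(t,z(t))$. Its slope is $o(1)$, and $|q-p|-h\le72m^2s$. Let $p^+$ and $q^-$ be its points with first coordinates $(k-1)h+m^3s/2$ and $kh-m^3s/2$. Consider the tube
$$U=\{(t,z):(k-1)h+2R\le t\le kh-2R,\ |z-z(t)|\le w/2\},$$
and let $T_U$ be the passage time from $p^+$ to $q^-$ over curves in $U$.

The triple $(U,p^+,q^-)$ is the image of a fixed triple under an invertible affine map depending continuously on $(x,y)$. Since $\rho$ is continuous and positive, $T_U$ is continuous in $(x,y)$.

Truncate $(T_U-|q^--p^+|)/s$ to $[-1,1]$. Multiply the result by a continuous cutoff with values in $[0,1]$ that equals one when $|x|,|y|\le5m$ and vanishes when $\max(|x|,|y|)\ge6m$. This defines $V_k$.

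Give the variable at $(z_1,z')\in\mathbf Z\times\mathbf Z^D$ the new label $(z_1/h,z'/w)$. Since $T_U$ depends only on variables within distance $R$ of $U$, (V1) holds.

*Proof of (2.4).* On $\mathcal G$, let $z$ lie on a route from $p^+$ to $q^-$. By (2.3), $z$ is within distance $o(w)$ of the line, and
$$(p^+-z)\cdot e_1\le|q^--z|-(q^--p^+)\cdot e_1\le73m^2s .$$
Likewise $(z-q^-)\cdot e_1\le73m^2s$. So the route lies in $U$, and $T_U=T(p^+,q^-)$. The truncation is inactive because $X(p^+,q^-)=o(s)$. Proposition 2 now gives (2.4).

*Proof of (V2).* Let $|a|,|b|\le m$. Let $O$ be the plane rotation taking $e_1$ to the direction of $p_k(b)-p_{k-1}(a)$. Then $\|O-I\|\le2mw/h$. Define the rigid motion
$$g(p)=p_{k-1}(a)+O(p-p_{k-1}(0)).$$
For $|x|,|y|\le4m$, the identity $w^2=hs$ gives
$$|g(p_{k-1}(x))-p_{k-1}(x+a)|=|(O-I)(0,wx)|\le8m^2s,$$
$$|g(p_k(y))-p_k(y+b)|\le|(O-I)(0,wy)|+\big(|p_k(b)-p_{k-1}(a)|-h\big)\le10m^2s .$$

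Construct $V_k'$ from $\rho'=\rho\circ g$ by the recipe above. It has the law of $V_k$ by (A3), and the function $X$ for $\rho'$ is $X(g\,\cdot,g\,\cdot)$.

When $\mathcal G$ holds for both $\rho$ and $\rho'$, Proposition 2 and (2.4) bound the supremum in (V2) by $C/m^3$. This happens w.o.p., and the supremum never exceeds $2$. So its $L^D$ norm is at most $1/m$ for large $N$. $\Box$

## 3. The wandering of routes in a typical direction

In this section and the next we work in the directed model, under (V1) and (V2). With $\epsilon$ as in Theorem 2, put
$$\sigma(t)=At^\epsilon,\qquad L=\lfloor D^{\epsilon/6}\rfloor .$$
We take $D$ larger than an absolute constant, so that $\epsilon<1/2$, $L\le D$ and $L$ is large. We then take $A$ large in terms of $D$.

Consider a subinterval of $[0,m]$ with integer endpoints and length $n\ge1$. For ease of notation we label it $[0,n]$. A *boundary condition* is a lower semicontinuous function $f:\mathbf R^D\times\mathbf R^D\to(-\infty,\infty]$, not identically infinite, with
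$$f(x,y)=\infty\quad\text{unless }|x|,|y|\le4(m-n).$$

A *path* is a sequence $\gamma=(\gamma_0,\dots,\gamma_n)$ in $\mathbf R^D$, extended to real times by linear interpolation. Put
$$\langle\gamma,u\rangle=\sum_{k=1}^n(\gamma_k-\gamma_{k-1})\cdot(u_k-u_{k-1}),\qquad\mathcal E(u)=\langle u,u\rangle .$$
A *shear* is a path $u$ with $u_0=u_n=0$. Shears are orthogonal to affine paths, and they satisfy $|u_k|\le\frac12\sqrt{n\mathcal E(u)}$. For a shear $u$ define
$$Z(u)=\min_\gamma\Big\{f(\gamma_0,\gamma_n)+\tfrac12\mathcal E(\gamma-u)+\sum_{k=1}^nV_k(\gamma_{k-1},\gamma_k)\Big\},\qquad Z=Z(0).$$

We shall prove by induction on $n$ that, for every interval of length $n$ and every boundary condition,
$$E\,e^{\lambda(Z-EZ)}\le2\quad\text{for }|\lambda|\le1/\sigma(n).\tag{3.1}$$
The case $n=m$ gives Theorem 2.

Changing one $V_k$ changes $Z$ by at most $2$. The bounded differences inequality therefore gives $Ee^{\lambda(Z-EZ)}\le e^{\lambda^2n/2}$, which proves (3.1) when $\sigma(n)\ge\sqrt n$.

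From now on we fix the interval and $f$, and we assume that (3.1) holds at all smaller lengths and that $\sigma(n)<\sqrt n$. Then
$$n>A^2,\qquad\sigma(n)\le n/A.\tag{3.2}$$
Each shear that we construct below has $\mathcal E(u)\le C(D)\sigma(n)$, for a constant $C(D)$ depending only on $D$. By (3.2), it has $\mathcal E(u)\le n/4$ once $A$ is large.

The *route* $\gamma^u$ is the lexicographically first minimizer for $Z(u)$. Let $\ell^u$ be the affine path with the same endpoints, and write
$$\gamma^u=\ell^u+u+\beta^u .\tag{3.3}$$
Then $\beta^u$ is a shear. Comparison with the path $\ell^u+u$ gives $\mathcal E(\beta^u)\le4n$. Hence, for any potentials bounded by one,
$$|\beta^u_k|\le n,\qquad\text{and}\qquad|\gamma^u_k|\le4(m-n)+2n\ \text{ if }\mathcal E(u)\le4n.\tag{3.4}$$
In particular $Z(u)$ depends on finitely many variables. Using $\gamma^u$ as a trial path for $Z(u+u')$ gives
$$Z(u+u')\le Z(u)-\langle\beta^u,u'\rangle+\tfrac12\mathcal E(u').\tag{3.5}$$

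A *block* is a subinterval $J=[i,j]$ of $[0,n]$ with integer endpoints. Its variables are the $\omega_{(t,z)}$ with $i<t\le j$. We write $E_J$ for expectation over these variables only.

**Lemma 1.** Let $\mathcal E(u)\le4n$, $n'\le n/2$ and $|\lambda|\le1/\sigma(n')$.

(a) If $u$ is affine on a block $J$ of length at most $n'$, then $E_Je^{\lambda(Z(u)-E_JZ(u))}\le2$.

(b) If $[0,n]$ is divided into $K$ such blocks, then $Ee^{\lambda(Z(u)-EZ(u))}\le2^K$.

**Proof.** (a) Fix the variables outside $J$, and let $x,y$ be the positions of the path at the ends of $J$. Since $u$ is affine on $J$, the contributions of $J$ to $\mathcal E(\gamma-u)$ and to $\mathcal E(\gamma)$ differ by an affine function of $y-x$.

Minimizing over the rest of the path therefore expresses $Z(u)$ as an unsheared minimum on $J$, with a lower semicontinuous boundary term $f'(x,y)$. By (3.4), the minimum is unchanged if we set $f'=\infty$ unless $|x|,|y|\le4(m-|J|)$. The induction hypothesis now applies.

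(b) Reveal the blocks $J_1,\dots,J_K$ in order, with filtration $(\mathcal F_j)$. The $j$th martingale difference of $Z(u)$ is $E[Z(u)-E_{J_j}Z(u)\mid\mathcal F_j]$. By (a) and Jensen's inequality, its exponential moment at $\lambda$, given $\mathcal F_{j-1}$, is at most $2$. $\Box$

The next lemma is the only place where (V2) is used.

**Lemma 2.** If $u_1,u_2$ are shears with $\mathcal E(u_i)\le n$, then $|EZ(u_2)-EZ|\le1$ and
$$\|Z(u_1)-Z(u_2)\|_L\le2\|\langle\beta^0,u_1-u_2\rangle\|_L+\mathcal E(u_1-u_2)+4 .$$

**Proof.** Write $u=u_2$ and substitute $\gamma+u$ for $\gamma$. This shows that $Z(u+u')$ is the minimum with shear $u'$ for the potentials $V_k(x+u_{k-1},y+u_k)$.

Apply (V2) independently for each $k$, and let $Z'(\cdot)$ denote the minima for the copies $V'_k$. For $\mathcal E(u')\le4n$, the routes of both problems stay in the ball of radius $4m$, by (3.4). Hence
$$\Big\|\sup_{\mathcal E(u')\le4n}|Z(u+u')-Z'(u')|\Big\|_D\le n/m\le1 .$$
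Taking $u'=0$ proves the first claim.

It also follows that $Z(u_1)-Z(u_2)$ is within $2$, in $L^D$ norm, of a copy of $Z(u_1-u_2)-Z$. So by (3.5),
$$\|(Z(u_1)-Z(u_2))_+\|_L\le\|\langle\beta^0,u_1-u_2\rangle\|_L+\tfrac12\mathcal E(u_1-u_2)+2 .$$
Exchange $u_1$ and $u_2$, and add the two bounds. $\Box$

We now use the dimension. Put
$$\kappa=\sigma(2n/D)\ge1 .$$
Let $v$ be uniform on the unit sphere of $\mathbf R^D$ and independent of $\omega$. For the rest of this section, norms are taken over both $\omega$ and $v$.

A *profile* is a real sequence $\varphi_0,\dots,\varphi_n$ with $\varphi_0=\varphi_n=0$ whose slope changes at most $D$ times. For $y\in\mathbf R^D$, the path $\varphi y$ is a shear. We use the notation $\mathcal E$ for profiles as well.

**Lemma 3.** For every profile $\varphi$,
$$\|\langle\beta^0,\varphi v\rangle\|_L\le C\sqrt{L\kappa\,\mathcal E(\varphi)} .$$

**Proof.** We may assume $\mathcal E(\varphi)=1$. Define the random vector $Y\in\mathbf R^D$ by $Y\cdot y=\langle\beta^0,\varphi y\rangle$.

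Let $\mathcal N$ be a $1/2$-net of the unit sphere with $|\mathcal N|\le5^D$, so that $\max_{y\in\mathcal N}Y\cdot y\ge|Y|/2$. For $y\in\mathcal N$ put $u_y=\sqrt{D\kappa}\,\varphi y$. Let $M$ be the maximum of $|Z(u)-EZ(u)|$ over $u=0$ and all the $u_y$.

Divide $[0,n]$ into $D$ blocks of length at most $2n/D$, and subdivide them wherever the slope of $\varphi$ changes. This gives at most $2D$ blocks, and each $u_y$ is affine on all of them. By Lemma 1(b),
$$Ee^{M/\kappa}\le2(5^D+1)2^{2D}\le e^{4D}.$$
Thus $P(M>\kappa(4D+t))\le e^{-t}$, and $\|M\|_L\le\kappa(4D+L)\le5D\kappa$.

By (3.5) and the first claim of Lemma 2,
$$\tfrac12\sqrt{D\kappa}\,|Y|\le\tfrac12D\kappa+\max_{y\in\mathcal N}\big(Z-Z(u_y)\big)\le\tfrac12D\kappa+1+2M .$$
Hence $\||Y|\|_L\le23\sqrt{D\kappa}$.

Finally, a coordinate of $v$ satisfies $\|v_1\|_L\le\sqrt{L/D}$. Indeed, for a standard Gaussian vector $\xi$ in $\mathbf R^D$,
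$$\sqrt L\ge\|\xi_1\|_L=\||\xi|\|_L\|v_1\|_L\ge\sqrt D\,\|v_1\|_L .$$
Since $v$ is independent of $Y$, we get $\|Y\cdot v\|_L=\||Y|\|_L\|v_1\|_L\le23\sqrt{L\kappa}$. $\Box$

**Proposition 4.** There are absolute constants $C$ and $C_1\ge1$ such that, with $r=C_1\sqrt{L\kappa n}$, every profile $\psi$ with $\mathcal E(\psi)\le n/4$ satisfies
$$\|Z(\psi v)-Z\|_L\le C(L\kappa+\mathcal E(\psi))\qquad\text{and}\qquad P\Big(\max_k|v\cdot\beta^{\psi v}_k|>r\Big)\le e^{-L}.$$

**Proof.** Apply Lemma 2 for fixed $v$, take the norm in $v$, and use Lemma 3. For any profile $\varphi$ with $\mathcal E(\varphi)\le n/4$, this gives
$$\|Z((\psi+\varphi)v)-Z(\psi v)\|_L\le C(L\kappa+\mathcal E(\varphi)).\tag{3.6}$$
Using $(0,\psi)$ in place of $(\psi,\varphi)$ proves the first claim.

For the second, suppose first that $\mathcal E(\varphi)=L\kappa$. By (3.5) with $u'=\pm\varphi v$,
$$|\langle\beta^{\psi v},\varphi v\rangle|\le\tfrac12L\kappa+\max_\pm|Z((\psi\pm\varphi)v)-Z(\psi v)| .$$
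By (3.6), the left side has norm at most $CL\kappa$. By homogeneity,
$$\|\langle\beta^{\psi v},\varphi v\rangle\|_L\le C\sqrt{L\kappa\,\mathcal E(\varphi)}\quad\text{for every profile }\varphi.\tag{3.7}$$

Put $b_k=v\cdot\beta_k^{\psi v}$. For $i<j$, let $\varphi$ be the profile with increments $\varphi_k-\varphi_{k-1}=1\{i<k\le j\}-(j-i)/n$. Then $\mathcal E(\varphi)\le j-i$ and $\langle\beta^{\psi v},\varphi v\rangle=b_j-b_i$. So (3.7) gives
$$\|b_j-b_i\|_L\le C\sqrt{L\kappa(j-i)} .$$

Each $b_k$ is a sum of increments over dyadic subintervals of $[0,n]$, at most one of each length. There are at most $n2^{-j}$ such intervals of length $2^j$. Since $L\ge4$,
$$\big\|\max_k|b_k|\big\|_L\le C\sum_{j:\,1\le 2^j\le n}(n2^{-j})^{1/L}\sqrt{L\kappa2^j}\le C\sqrt{L\kappa n}.$$
Markov's inequality completes the proof. $\Box$

## 4. Proof of Theorem 2

We need the inequality of van den Berg, Kesten and Reimer (see Reimer (2000)), in the form proved by Arratia, Garibaldi and Hales (2018). For Borel sets $\mathcal A_1,\mathcal A_2$ in a finite-dimensional cube with Lebesgue measure,
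$$P(\mathcal A_1\,\square\,\mathcal A_2)\le P(\mathcal A_1)P(\mathcal A_2).\tag{4.1}$$
Here $\xi\in\mathcal A_1\square\mathcal A_2$ means that there are disjoint sets of coordinates $S_1,S_2$ such that every point agreeing with $\xi$ on $S_i$ lies in $\mathcal A_i$.

**Lemma 4.** Let $H_1,H_2$ be bounded Borel functions on such a cube, with $Ee^{\pm(H_i-EH_i)/\nu}\le2$ for some $\nu>0$. Let $\mathcal C$ be a Borel set. Suppose that for each $\xi\notin\mathcal C$ there are disjoint sets of coordinates $S_1,S_2$ such that $H_i(\xi')\le H_i(\xi)$ whenever $\xi'=\xi$ on $S_i$.

Let $\theta=|\lambda|\nu\le1/(8\log L)$, $W=e^{\lambda(H_1-H_2)}$ and $W_0=e^{\lambda(EH_1-EH_2)}$. Then
$$Ee^{\lambda H_1}Ee^{-\lambda H_2}-EW\le C\theta^2(\log L)^2\,W_0\big(P(\mathcal C)+1/L\big),\tag{4.2}$$
$$W_0\big(P(\mathcal C)+1/L\big)\le C\,E\big[W(1_{\mathcal C}+1/L)\big].\tag{4.3}$$

**Proof.** We may assume $\lambda\ne0$ and $EH_i=0$, so that $W_0=1$. Put
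$$c(t,t')=P(H_1\le t,H_2\le t')-P(H_1\le t)P(H_2\le t').$$
By (4.1), $c(t,t')\le P(\mathcal C)$. The covariance of two indicators is also at most the probability of either event or of its complement. So the exponential moments give $c(t,t')\le2e^{-x}$, where $x=\max(|t|,|t'|)/\nu$.

By Hoeffding's covariance identity, the left side of (4.2) equals
$$\lambda^2\iint e^{\lambda(t-t')}c(t,t')\,dt\,dt'\le8\theta^2\int_0^\infty xe^{2\theta x}\min\big(P(\mathcal C),2e^{-x}\big)\,dx .$$
The part of the last integral with $x\le4\log L$ is at most $C(\log L)^2P(\mathcal C)$. The rest is at most $C(\log L)/L^2$, since $2\theta\le1/2$. This proves (4.2).

If $W<1/e$, then $\lambda H_1<-1/2$ or $\lambda H_2>1/2$. This has probability at most $4e^{-1/(2\theta)}\le1/L$. Hence $P(\mathcal C)\le eE[W1_{\mathcal C}]+1/L$. Also $EW\ge1$ by Jensen's inequality, and (4.3) follows. $\Box$

**Proof of Theorem 2.** We complete the induction begun in Section 3. By Jensen's inequality it suffices to prove (3.1) for $\lambda=\pm1/\sigma(n)$. We may assume $|\lambda|\le1/A\le1/10$.

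Put $\nu=\sigma(2n/L)$ and $\theta=|\lambda|\nu=(2/L)^\epsilon$. Our choice of $\epsilon$ gives $D^{\epsilon^2/3}=(\log D)^3$. Therefore
$$|\lambda|L^5\kappa=L^5(2/D)^\epsilon\le2D^{-\epsilon/6},\qquad\theta^2(\log L)^3\le C\epsilon^3.\tag{4.4}$$
Both bounds tend to zero as $D\to\infty$. In particular $\theta\le1/(8\log L)$.

*Step 1: a shear that separates the routes.* Divide $[0,n]$ into blocks $J_1,\dots,J_L$ with lengths between $n/(2L)$ and $2n/L$. With $r$ from Proposition 4, let
$$Q(t)=L^2r\,\frac{t(n-t)}{n^2}.$$
Let $\psi$ be the profile that equals $Q$ at the endpoints of the blocks and is affine on each block. Then
$$|\psi(t)-Q(t)|\le r,\qquad\mathcal E(\psi)\le L^4r^2/n=C_1^2L^5\kappa .$$

Apply Proposition 4 to the profiles $0$ and $\psi$. For a suitable absolute constant $C_2$, each of the events
$$\mathcal B_1=\big\{\max_k|v\cdot\beta^0_k|>r\big\},\quad\mathcal B_2=\big\{\max_k|v\cdot\beta^{\psi v}_k|>r\big\},\quad\mathcal B_3=\big\{|Z(\psi v)-Z|>C_2L^5\kappa\big\}$$
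has probability at most $e^{-L}$. So we can fix a deterministic unit vector $v$ for which
$$P(\mathcal B_1)+P(\mathcal B_2)+P(\mathcal B_3)\le3e^{-L}.\tag{4.5}$$
Put $u=\psi v$.

Let $\omega,\tilde\omega$ be any two configurations, and let $\gamma=\gamma^0(\omega)$ and $\tilde\gamma=\gamma^u(\tilde\omega)$. Call a block $J_j$ *close* if $|\gamma(t)-\tilde\gamma(t)|\le2$ for some real $t\in J_j$. We claim that
$$\text{if }\omega\notin\mathcal B_1\text{ and }\tilde\omega\notin\mathcal B_2,\text{ then at most }16\text{ blocks are close.}\tag{4.6}$$

To see this, consider the quadratic polynomial
$$Q^*(t)=Q(t)+v\cdot\big(\ell^u(\tilde\omega)(t)-\ell^0(\omega)(t)\big).$$
By (3.3), $|Q^*(t)|\le2+3r\le5r$ whenever $|\gamma(t)-\tilde\gamma(t)|\le2$. If three such times have consecutive gaps $g_1,g_2$, the second divided difference of $Q^*$ gives
$$\frac{L^2r}{n^2}\le\frac{10r}{g_1g_2}.$$
Suppose that $17$ blocks are close, and take such times in the first, ninth and seventeenth of them. Then $g_1,g_2\ge7n/(2L)$, which contradicts the last inequality. This proves (4.6).

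*Step 2: interpolation.* Let $\omega^*$ be an independent copy of $\omega$. For $\tau\in[0,1]$, let $S\subset\{1,\dots,L\}$ contain each index independently with probability $\tau$, independently of $\omega$ and $\omega^*$. Let $\tilde\omega$ equal $\omega$ on the blocks $J_j$ with $j\in S$, and $\omega^*$ elsewhere. Then $\tilde\omega$ has the law of $\omega$. Define
$$W=\exp\big(\lambda[Z(0)(\omega)-Z(u)(\tilde\omega)]\big),\qquad\Phi(\tau)=EW .$$

By Lemma 2 and Jensen's inequality, $\Phi(\tau)\ge e^{-|\lambda|}\ge1/2$. At $\tau=0$ the two minima are independent, so in the same way
$$Ee^{\lambda(Z-EZ)}\le e^{|\lambda|}\Phi(0).\tag{4.7}$$

Since $4|\lambda|\le1/\nu$, Lemma 1(b) and the Cauchy–Schwarz inequality give $EW^2\le e^{2|\lambda|}2^L\le2^{L+1}$. Hence any event $\mathcal B$ with $P(\mathcal B)\le3e^{-L}$ satisfies
$$L\,E[W1_{\mathcal B}]\le L\sqrt{6(2/e)^L}\le1/10.\tag{4.8}$$
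At $\tau=1$ we have $\tilde\omega=\omega$. Using (4.8) for $\mathcal B_3$, and then (4.4),
$$\Phi(1)\le e^{C_2|\lambda|L^5\kappa}+1/10\le e^{1/10}+1/10.\tag{4.9}$$

*Step 3: comparing $\Phi(0)$ with $\Phi(1)$.* The function $\Phi$ is a polynomial. For $0<\tau<1$, Russo's formula gives
$$-\Phi'(\tau)=\sum_{j=1}^L\big(E[W\mid j\notin S]-E[W\mid j\in S]\big).\tag{4.10}$$

Fix $j$. Condition on $S\setminus\{j\}$ and on the variables of $\omega$ and $\omega^*$ outside $J_j$. The two minima become functions $H_1,H_2$ of the variables of $J_j$. They are evaluated at the same point if $j\in S$, and at independent points if $j\notin S$. So the conditional version of the $j$th term in (4.10) is the left side of (4.2).

We check the hypotheses of Lemma 4. The exponential moments hold by Lemma 1(a), because $u$ is affine on $J_j$. Let $\mathcal C$ be the set of common values of the variables of $J_j$ for which $J_j$ is close. Let $S_1$ consist of the labels $(t,z)$ of this block with $|z-\gamma(t)|\le1$, and define $S_2$ likewise from $\tilde\gamma$. Outside $\mathcal C$ these two sets are disjoint. By (V1), changing variables outside $S_i$ leaves the cost of the corresponding route unchanged, so it cannot increase $H_i$.

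Lemma 4 now gives two bounds. First, by (4.2), and since $EW_0\le\Phi(\tau)$ by the conditional Jensen inequality,
$$-\Phi'(\tau)\le C\theta^2(\log L)^2\,L\,\Phi(\tau).$$
Second, let $K$ be the number of close blocks. By (4.2) and (4.3),
$$-\Phi'(\tau)\le C\theta^2(\log L)^2\sum_jE\big[W(1\{J_j\text{ close}\}+1/L)\mid j\in S\big]\le\frac{C\theta^2(\log L)^2}{\tau}E[W(K+1)].$$
By (4.5), (4.6) and (4.8), we have $E[W(K+1)]\le17\Phi(\tau)+1/10\le18\Phi(\tau)$.

Combining the two bounds,
$$-\frac{\Phi'(\tau)}{\Phi(\tau)}\le C\theta^2(\log L)^2\min(L,1/\tau).$$
Integrate over $[0,1]$ and use (4.4):
$$\Phi(0)\le\exp\big(C\theta^2(\log L)^3\big)\Phi(1)\le e^{1/10}\Phi(1).$$
With (4.7) and (4.9), this yields
$$Ee^{\lambda(Z-EZ)}\le e^{1/5}(e^{1/10}+1/10)<2 .$$
This proves (3.1). Every lower bound required of $D$ was absolute, and every lower bound required of $A$ depended only on $D$. Theorem 2 follows. $\Box$

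## 5. Proof of Theorem 1

Let $D=d-1\ge D_0$ and $\epsilon=3\sqrt{\log\log D/\log D}$. We first show that
$$\chi\le\epsilon.\tag{5.1}$$
We may suppose $\chi>0$. Take the scales (2.1) and the functions $V_k$ of Proposition 3, and let $Z_m$ be the corresponding directed minimum.

For $|x|,|y|\le m$, Taylor's formula gives
$$|p_k(y)-p_{k-1}(x)|=h+\tfrac s2|y-x|^2+O(m^4s^2/h).$$
So by (2.2) and (2.4), on $\mathcal G$,
$$T(p_{k-1}(x),p_k(y))=h+s\big(\tfrac12|y-x|^2+V_k(x,y)\big)+O(s/m^3).\tag{5.2}$$

The route for $Z_m$ satisfies $|\gamma_k|\le m$ by (3.4). Summing (5.2) along it and using the triangle inequality gives $T(0,Ne_1)\le N+sZ_m+s$ on $\mathcal G$, for large $N$.

Conversely, on $\mathcal G$ every point $z$ of a route from $0$ to $Ne_1$ satisfies $|z|+|Ne_1-z|\le N+CN^{\alpha'}$. Its distance from the axis is therefore at most
$$CN^{(1+\alpha')/2}\le N^{(1+\alpha)/2}\le mw .$$
For $0<k<m$, the first point of the route with first coordinate $kh$ is thus $p_k(\gamma_k)$ for some $|\gamma_k|\le m$. These points occur in order along the route. Put $\gamma_0=\gamma_m=0$ and sum (5.2) to get the reverse inequality. Hence
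$$|T(0,Ne_1)-N-sZ_m|\le s\quad\text{on }\mathcal G.\tag{5.3}$$

Both $T(0,Ne_1)$ and $s|Z_m|$ are at most $CN$, and $\mathcal G$ holds w.o.p. So the means of $T(0,Ne_1)$ and $N+sZ_m$ differ by at most $2s$ for large $N$. By (5.3) and Theorem 2, for each $\eta>0$,
$$|T(0,Ne_1)-ET(0,Ne_1)|\le3s+sm^\epsilon N^\eta\le N^{(1-\delta)\alpha+\delta\epsilon+2\eta}\quad\text{w.o.p.}$$
For small $\eta$, Proposition 1(b) gives
$$\chi\le(1-\delta)\alpha+\delta\epsilon+2\eta .$$
The number $\delta=\chi/40$ does not depend on $\alpha$ or $\eta$. Letting $\eta\downarrow0$ and $\alpha\downarrow\chi$ gives $\delta\chi\le\delta\epsilon$, which is (5.1).

For $d$ above an absolute constant we have $\epsilon<\epsilon_d<1$. Fix $\alpha_0\in(\epsilon,\epsilon_d)$. The gap between $\alpha_0$ and $\epsilon_d$ absorbs all constants below, including the normalization $\mu=1$.

By (5.1) and (A3), $|X(0,x)|\le|x|^{\alpha_0}$ w.o.p. This proves (1.1). Since $T(0,x)\le\rho_+|x|$, the bounds on the mean and the variance follow, even with $\alpha_0$ in place of $\epsilon_d$.

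By Proposition 1(a) and the Borel–Cantelli lemma, almost surely $|X(0,x)|\le|x|^{\alpha_0}$ for all large $|x|$. Hence, for large $t$, both $B(t)$ and $G(t)$ contain $(t-Ct^{\alpha_0})B_d$ and are contained in $(t+Ct^{\alpha_0})B_d$. This proves (1.2).

Finally, by Proposition 1(a), w.o.p. every point $z$ of every route from $0$ to $x$ satisfies $|z|+|x-z|\le|x|+C|x|^{\alpha_0}$. Such a point lies within distance $C|x|^{(1+\alpha_0)/2}$ of $[0,x]$. Theorem 1 follows. $\Box$
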